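# Twisted traces on quantum loop algebras and quantization of the elliptic Hamiltonian structures for an arbitrary parabolic subalgebra

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $\mathfrak g$ be a simple complex Lie algebra and $G$ its adjoint group. Let $P\subset G$ be a proper parabolic subgroup, with Levi subgroup $L$ and Lie algebra $\mathfrak p=\mathfrak l\oplus\mathfrak u$. Feigin and Odesskii [2] found a Hamiltonian (that is, Poisson) structure on the moduli space $\mathcal M(\mathcal E,\mathfrak p)$ of $P$-bundles on an elliptic curve $\mathcal E$. At a bundle $\mathcal P$ it is the map

$$H^1(\mathfrak p_{\mathcal P})^*=H^0((\mathfrak g/\mathfrak u)_{\mathcal P})\longrightarrow H^1(\mathfrak u_{\mathcal P})\longrightarrow H^1(\mathfrak p_{\mathcal P}).\tag{1}$$

In [2,4] they posed the problem of quantizing the coordinate rings of the components of this space. One wants a family of algebras that depends on a complex number $\tau$, not just on a formal parameter, and keeps the Hilbert function of the commutative ring.

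They constructed such algebras in special cases. The algebras $Q_{n,k}(\mathcal E,\tau)$ of [1] correspond to the stabilizer of a line in $sl_{k+1}$. Their flatness was proved by Tate and Van den Bergh [5] for $k=1$, and by Chirvasitu, Kanda and Smith [6] for $\tau$ of infinite order. Borel subalgebras are treated in [2,3] by a functional realization. For parabolic subalgebras of $sl_N$ and stable Levi bundles, the existence of a flat quantization is stated without proof in [4, Proposition 4]. The classical bosonization of [4] was later studied geometrically in [7]. We know of no earlier construction for general parabolic subalgebras outside type $A$.

In this paper we solve the problem for all $\mathfrak g$, $\mathfrak p$ and $\mathcal E$, and for all positive components. The components are numbered by $\mu\in\pi_1(L)$. We call $\mu$ *positive* if every irreducible $\mathfrak l$-summand of $\mathfrak u^*$ gives a vector bundle of positive degree. For $Q_{n,k}$ this is the condition $n>0$.

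The coordinate ring of a positive component is described in §1. The $L$-bundles $\mathcal L_\lambda$ of degree $\mu$ depend on a parameter $\lambda$ in a subspace $\mathfrak a$ of the Cartan subalgebra. For general $\lambda$, the space $\mathfrak a$ is also the Lie algebra of $\operatorname{Aut}\mathcal L_\lambda$. The $P$-bundles over $\mathcal L_\lambda$ form an affine space with coordinates $x_1,\dots,x_n$. The coordinate ring is $M[x_1,\dots,x_n]$, where $M$ is the field of meromorphic functions on $\mathfrak a$. It is graded by the weights of $\mathfrak a$, and its Hilbert function over $M$ is

$$\prod_\alpha(1-t^\alpha)^{-(\nu,\alpha)\dim\mathfrak u_\alpha}.\tag{2}$$

Here $\mathfrak u_\alpha$ are the weight spaces of $\mathfrak a$ in $\mathfrak u$, and $\nu$ is the projection of $\mu$ to the centre $\mathfrak z\subset\mathfrak a$ of $\mathfrak l$. We write $\gamma^\circ$ for the orthogonal projection of a weight $\gamma$ to $\mathfrak a\cap\nu^\perp$.

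**Theorem.** *Let $\mu$ be positive. For every $\tau\in\mathbb C$ there is a graded associative product $*$ on $M[x_1,\dots,x_n]$. The resulting algebras $Q_{\mathfrak p,\mu}(\mathcal E,\tau)$ all have the Hilbert function (2), and they have the following properties.*

*(a) For $\varphi,\varphi'\in M$ and monomials $x^{\mathbf a},x^{\mathbf b}$ of degrees $\gamma,\gamma'$,*

$$\varphi x^{\mathbf a}*\varphi'x^{\mathbf b}=\varphi(\lambda-\tau\gamma'^\circ)\,\varphi'(\lambda+\tau\gamma^\circ)\sum_{\mathbf c}c_{\mathbf{ab}}^{\mathbf c}(\tau,\lambda)\,x^{\mathbf c}.\tag{3}$$

*The functions $c_{\mathbf{ab}}^{\mathbf c}$ are meromorphic on $\mathbb C\times\mathfrak a$ and have no pole along any hyperplane $\tau=\mathrm{const}$. They are entire if $\mathfrak a=\mathfrak z$, which holds when the bundles $\mathcal L_\lambda$ are stable.*

*(b) At $\tau=0$ the product is the usual one. The first order term of the commutator is a Poisson bracket, which induces on $\mathcal M(\mathcal E,\mathfrak p)$ a nonzero constant multiple of (1).*

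*(c) For $\tau$ outside a countable set, $Q_{\mathfrak p,\mu}(\mathcal E,\tau)$ is a noetherian domain, and the ordered $*$-monomials in $x_1,\dots,x_n$ form a basis over $M$.*

*(d) If $\dim\mathfrak a=1$, one can put $\lambda=0$ and obtain a connected graded $\mathbb C$-algebra. For $\tau$ outside a countable set it is a noetherian Artin–Schelter regular domain of global dimension $n$, and it is Koszul if $\mathfrak u$ is abelian.*

Part (d) applies to infinitely many components for every simple $\mathfrak g$, including the exceptional ones. We do not treat components that are not positive. We do not prove that the algebra depends only on the image of $\tau$ in an elliptic curve. We compare it with the earlier quantum algebras only for $sl_2$, where it gives the functional realization of $Q_n$.

The construction does not use elliptic $R$-matrices. The elements of $Q_{\mathfrak p,\mu}(\mathcal E,\tau)$ are twisted traces on a subalgebra $N$ of the quantum loop algebra of $\mathfrak g$, and the product is dual to a coproduct on $N$. The curve $\mathcal E$ enters only through the twist. The coproduct is an infinite sum, so the main work is to prove convergence for all $\tau$.

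Several ideas come from earlier work. Bundles on $\mathcal E$ are twisted conjugacy classes of loops (Looijenga; see [9]). Balduzzi [8] obtained (1) by Poisson reduction from a loop group and suggested quantizing this reduction. The $q$-$W$ algebras of Sevostyanov [10] are an analogue for finite-dimensional groups. Our affine space is that of the parabolic construction [11], written in a Birkhoff–Guenther normal form (see [12]). The element $w$ of §1 is a fundamental element in the sense of [13]. Coproducts obtained as limits of braid group twists go back to Khoroshkin and Tolstoy [14]; see [15] for related coproducts. The recursion (13) below is a form of the linear equation for dynamical twists [16,17].

The paper is arranged as follows.

In **§1** we attach root vectors and coordinates to a positive component.

In **§2** we construct the algebra $N$ and its coproduct, and in **§3** we estimate its structure constants.

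In **§4** we construct $Q_{\mathfrak p,\mu}(\mathcal E,\tau)$ and prove (a).

In **§5** we compute the classical limit and prove (b).

In **§6** we prove (c) and (d) and give examples.

## Notations

We write $\mathcal E=\mathbb C^*/p^{\mathbb Z}$, where $p=e^{2\pi i\eta}$ and $\operatorname{Im}\eta>0$. We put $v=e^{2\pi i\tau}$ and $v^c=e^{2\pi i\tau c}$.

A Cartan subalgebra $\mathfrak h\subset\mathfrak l$ is identified with its dual by the invariant form with $(\alpha,\alpha)=2$ for short roots. The loop algebra $L\mathfrak g=\mathfrak g[z^{\pm1}]$ is graded by the affine root lattice $\Lambda$. The variable $z$ has weight $\delta$, which lies in the kernel of the form. The positive affine root spaces span $\hat{\mathfrak n}$. The extended affine Weyl group contains the translations $t_\omega(\beta)=\beta+(\omega,\beta)\delta$, where $\omega$ is a coweight. The *height* is the grading of $L\mathfrak g$ in which $L\mathfrak l$ has degree $0$ and $L\mathfrak u$ is generated in degree $1$.

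Let $\mathbf U$ be the quantum loop algebra of $\mathfrak g$ over $\mathbb C(v)$, that is, the untwisted quantum affine algebra at level zero. Let $\mathbf U^+$ be the subalgebra generated by the Chevalley generators $E_i$, including $E_0$. The weight of $X$ is $|X|$. We denote by $T_i$ the inverses of the braid operators of [19]. Up to a sign on each weight space, they are the operators $T'_{i,-1}$ of [18]. Together with the diagram automorphisms they define operators $T_w$. We use the following known facts.

**(U1)** [18]. The rule $E_i\mapsto E_i\otimes1+1\otimes E_i$ defines a homomorphism $r^+:\mathbf U^+\to\mathbf U^+\otimes\mathbf U^+$ for the product

$$(X\otimes X')(Z\otimes Z')=v^{(|X'|,|Z|)}XZ\otimes X'Z'.$$

There is a nondegenerate symmetric form with $\langle X,ZZ'\rangle=\langle r^+X,Z\otimes Z'\rangle$. Put $\mathbb A=\mathbb C[v^{\pm1}]$. The divided power form $\mathbf U_{\mathbb A}$ is stable under all $T_w$, and $\mathbf U^+_{\mathbb A}=\mathbf U^+\cap\mathbf U_{\mathbb A}$ is stable under $r^+$. At $v=K_i=1$ these forms specialize to $U(L\mathfrak g)$ and $U(\hat{\mathfrak n})$. A subscript $\mathbb A$ will always mean intersection with $\mathbf U_{\mathbb A}$.

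**(U2)** [18, 38.2 and 40.2], [20, Theorems 1.1 and 1.3], [21]. For a reduced word $(i_1,\dots,i_n)$ of $w$, put $y_k=T_{i_1}\cdots T_{i_{k-1}}E_{i_k}$. The monomials $y_1^{(c_1)}\cdots y_n^{(c_n)}$ are orthogonal, with norms $\prod\langle E_{i_k}^{(c_k)},E_{i_k}^{(c_k)}\rangle$. They span a subalgebra $\mathbf U^+[w]$ that does not depend on the word, and they form an $\mathbb A$-basis of $\mathbf U^+[w]_{\mathbb A}$. Multiplication

$$\mathbf U^+[w]\otimes(\mathbf U^+\cap T_w\mathbf U^+)\to\mathbf U^+$$

is an isometric isomorphism, and it is also bijective on $\mathbb A$-forms. The second factor decreases when the word is lengthened on the right, and $T_w$ maps $\mathbf U^+\cap T_w^{-1}\mathbf U^+$ isometrically onto it.

It follows that $\mathbf U^+\cap T_w\mathbf U^+$ is the orthogonal complement of a right ideal. Applying the antiautomorphism that fixes the $E_i$, we see that $\mathbf U^+\cap T_w^{-1}\mathbf U^+$ is the orthogonal complement of a left ideal and has the character of $U(\hat{\mathfrak n}\cap w^{-1}\hat{\mathfrak n})$.

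**(U3)** [19, §§3–4], [22]. The algebra $\mathbf U$ has Drinfeld generators $x^\pm_{ik},h_{ik},K_i^{\pm1}$ for $i\ne0$, with $x^+_{i0}=E_i$. As a vector space it is the tensor product of three subalgebras, generated respectively by the $x^-_{ik}$, by the $h_{ik}$ and $K_i^{\pm1}$, and by the $x^+_{ik}$. With $c=(\alpha_i,\alpha_j)$ one has

$$x^+_{i,k+1}x^+_{jl}-v^cx^+_{jl}x^+_{i,k+1}=v^cx^+_{ik}x^+_{j,l+1}-x^+_{j,l+1}x^+_{ik}.\tag{4}$$

For dominant $\omega$, the operator $T_{t_\omega}$ fixes $h_{ik}$ and $K_i$. It sends $x^\pm_{ik}$ to $x^\pm_{i,k\pm(\omega,\alpha_i)}$, up to a sign independent of $k$.

## §1. Root vectors and coordinates for a component of $\mathcal M(\mathcal E,\mathfrak p)$

A holomorphic multiplier $m:\mathbb C^*\to P$ defines the bundle whose sections satisfy $s(z)=m(z)s(z/p)$. Its degree $\mu$ is the homotopy class of $m$. With this convention, $\mu$ is positive when $\nu(\alpha):=(\nu,\alpha)>0$ for all roots $\alpha$ of $\mathfrak u$.

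Consider the affine space of real functionals $\xi$ on $\Lambda$ with $\xi(\delta)=1$, and fix an alcove for the affine roots of $L$. This alcove is the product of a polytope and $\mathfrak z_{\mathbb R}$. The extended affine Weyl group of $L$ has exactly one element $w$ of class $\mu$ that preserves it. This element fixes the barycentre of the polytope and translates $\mathfrak z_{\mathbb R}$. Let $\xi$ be a general rational point over the barycentre, and let $h$ be the order of $w$ on $\mathfrak h$. Then

$$\xi(w\beta)=\xi(\beta)+\nu(\beta),\qquad \nu(w\beta)=\nu(\beta),\qquad w^h=t_{h\nu}.\tag{5}$$

No affine root vanishes at $\xi$. After conjugating $P$, $w$ and $\xi$, we may assume that the positive affine roots are those with $\xi>0$. We put $\mathfrak a=\mathfrak h^w$ and denote by $\bar\beta$ the orthogonal projection of $\beta$ to $\mathfrak a$.

The roots of $L\mathfrak u$ are those with $\nu(\beta)>0$. The *slope* of such a root is $\xi(\beta)/\nu(\beta)$, and $w$ increases it by $1$. The positive roots that $w^{-k}$ makes negative are the roots of $L\mathfrak u$ with slope between $0$ and $k$. Hence $w^k$ has length $kn$, where $n$ is the length of $w$.

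A small general perturbation of the segment from $\xi$ to $\xi-\nu$ gives a reduced word of $w$ whose roots $\beta_1,\dots,\beta_n$ have nondecreasing slopes. Let $y_1,\dots,y_n$ be its root vectors. Put

$$T=T_w,\qquad y_{k+n}=Ty_k,\qquad\beta_{k+n}=w\beta_k\qquad(k\in\mathbb Z).$$

The $\beta_k$ are all the roots of $L\mathfrak u$, and their slopes $s_k$ are nondecreasing. At $v=1$ the element $y_k$ becomes a root vector $e_k\in L\mathfrak u$.

For a coweight $\omega$ put $Y_\omega=\bigcup_kT_{t_\omega}^{-k}\mathbf U^+[t_\omega^{2k}]$, and extend the form to $Y_\omega$ by $T_{t_\omega}$-invariance. Repeat any reduced word of $t_\omega$ periodically in both directions. By (U2), the ordered monomials in its root vectors form an orthogonal basis of $Y_\omega$. We put $Y=Y_{h\nu}$. It has the basis of ordered divided power monomials $y^{(\mathbf c)}$ in the $y_k$. Those with indices in an interval $I$ span a subalgebra $Y_I$.

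**Lemma 1.** *There are a dominant coweight $\omega$, conjugate to $h\nu$, and a braid operator $T'$ such that $T'T^hT'^{-1}=T_{t_\omega}$ and $T':Y\to Y_\omega$ is an isometric isomorphism. Every finite-dimensional $T$-stable subspace of $\mathbf U$ or of $L\mathfrak g$ is fixed pointwise by $T^h$.*

*Proof.* Suppose that $(\omega,\alpha_i)<0$ for some $i\ne0$, and let $\omega'$ be the reflection of $\omega$ in $\alpha_i$. Then $t_\omega$ has a reduced word ending in $i$. Since $t_\omega$ and $t_{\omega'}$ have equal length, moving this letter to the front gives a reduced word of $t_{\omega'}$. So $T_iT_{t_\omega}T_i^{-1}=T_{t_{\omega'}}$, and $T_i$ maps the root vectors of the first periodic word to those of the second, in order. Starting from $h\nu$, we reach a dominant coweight in finitely many such steps.

Now let $\omega$ be dominant. Grade the tensor decomposition in (U3) by the weights $\beta_-,\beta_+$ of the outer factors. The operator $T_{t_\omega}$ adds $(\omega,\beta_\pm)\delta$ to these weights. So a vector in a finite-dimensional stable subspace has only components with $(\omega,\beta_\pm)=0$. These components involve only generators fixed by $T_{t_\omega}$. The same argument applies at $v=1$. ∎

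For $\lambda\in\mathfrak a$ define a character of $\Lambda$ and an automorphism by

$$\chi_\lambda(\beta)=e^{2\pi i(\eta\xi(\beta)+(\lambda,\beta))},\qquad\sigma(X)=\chi_\lambda(|X|)^{-1}\,TX.$$

By (U3), the specialization of $T$ is $\mathbb C[z^{\pm1}]$-linear, so it is conjugation by a loop in $L$ representing $w$. Since $\chi_\lambda(\delta)=p$, on loops we have

$$(\sigma Z)(z)=\operatorname{Ad}a_\lambda(z)\,Z(z/p)$$

for a multiplier $a_\lambda:\mathbb C^*\to L$ of class $\mu$. Put $u(x)=\exp(x_1e_1)\cdots\exp(x_ne_n)$. These loops form a group whose Lie algebra is spanned by $e_1,\dots,e_n$.

Let $\mathcal L_\lambda$ and $\mathcal P_{x,\lambda}$ be the bundles with multipliers $a_\lambda$ and $u(x)a_\lambda$. We grade $M[x_1,\dots,x_n]$ by $\deg x_k=\bar\beta_k$. The roots $\beta_1,\dots,\beta_{hn}$ represent the orbits of $t_{h\nu}$ on the roots of $L\mathfrak u$, which gives the Hilbert function (2).

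**Proposition 1.** *Let $\lambda$ be general. Then $H^0(\mathfrak l_{\mathcal L_\lambda})=H^1(\mathfrak l_{\mathcal L_\lambda})=\mathfrak a$. Every $P$-bundle whose Levi quotient is identified with $\mathcal L_\lambda$ is isomorphic, compatibly with this identification, to exactly one $\mathcal P_{x,\lambda}$. The tangent map from $\mathbb C^n\times\mathfrak a$ to $H^1(\mathfrak p_{\mathcal P_{x,\lambda}})$ is onto, and its kernel is spanned by the Euler vector fields of the grading.*

*Proof.* A gauge transformation $g$ replaces $u=u(x)$ by $g^{-1}u\sigma(g)$. For a subquotient $V$ of the $P$-module $\mathfrak g$, the groups $H^0(V_{\mathcal P})$ and $H^1(V_{\mathcal P})$ are the kernel and cokernel of

$$\partial=\sigma-\operatorname{Ad}u^{-1}$$

on holomorphic maps $\mathbb C^*\to V$.

First take $u=1$. By Lemma 1, $\sigma^h$ acts on the weight $\beta$ of $L\mathfrak l$ by $\chi_\lambda(\beta)^{-h}$. For $\beta\neq0$ and general $\lambda$ this number is not $1$, and it tends to $0$ or $\infty$ as $|\xi(\beta)|\to\infty$. This proves the first assertion.

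On $L\mathfrak u$ we have $\sigma e_k=\chi_\lambda(\beta_k)^{-1}e_{k+n}$. The nonzero coefficients of an invariant series grow like $|p|^{-ck^2}$ with $c>0$, so $\sigma-1$ is injective on holomorphic loops. An invariant functional has arbitrary values on $e_1,\dots,e_n$, and its other values decay like $|p|^{ck^2}$, so it is continuous. Hence $e_1,\dots,e_n$ form a basis of the cokernel.

Induction on the height now gives the normal form $u(x)$ and its uniqueness. It also shows that $e_1,\dots,e_n$ form a basis of $H^1(\mathfrak u_{\mathcal P})$ for every $x$. The last assertion follows from the exact sequence $\mathfrak a\to H^1(\mathfrak u_{\mathcal P})\to H^1(\mathfrak p_{\mathcal P})\to\mathfrak a\to0$. ∎

## §2. The algebra $N$ and its coproduct

Put

$$N^+=\bigcap_{k\ge0}T^{-k}\mathbf U^+,\qquad N=\bigcup_{k\ge0}T^{-k}N^+,\qquad C=\bigcap_{k\in\mathbb Z}T^k\mathbf U^+.$$

By (U2), $T$ is isometric on $N^+$, so the form extends to a $T$-invariant form on $N$. Put $\mathfrak n=L\mathfrak u\oplus(\hat{\mathfrak n}\cap L\mathfrak l)$.

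**Proposition 2.** *(a) Multiplication $Y\otimes C\to N$ is an isometric isomorphism, and $T^h=1$ on $C$. We have $N_{\mathbb A}=\bigoplus y^{(\mathbf c)}C_{\mathbb A}$ and $N_{\mathbb A}/(v-1)=U(\mathfrak n)$. The part of $N$ of height zero is $C$.*

*(b) For homogeneous $X\in N$ and $\beta\in\Lambda$ there is a unique $r_\beta X\in N_\beta\otimes N_{|X|-\beta}$ with $\langle r_\beta X,Z\otimes Z'\rangle=\langle X,ZZ'\rangle$ for all $Z\in N_\beta$, $Z'\in N$. For each $\ell$, only finitely many $r_\beta X$ with $\xi(\beta)\le\ell$ are nonzero.*

*(c) The formal sum $rX=\sum_\beta r_\beta X=\sum X_{(1)}\otimes X_{(2)}$ is coassociative, is multiplicative for the product in (U1), commutes with $T$, and preserves $N_{\mathbb A}$. If $X\in Y$, then $X_{(2)}\in Y$. If $X=y_a$, then $X_{(1)}\in Y_{\ge a}C$.*

*Proof.* (a) Apply (U2) to $w^k$ and let $k\to\infty$. This gives $\mathbf U^+=Y_{\ge1}\otimes D$, where $D=\bigcap_{k\ge0}T^k\mathbf U^+$. Write a homogeneous $X\in N^+$ as $\sum y^{(\mathbf c)}X_{\mathbf c}$ with $X_{\mathbf c}\in D$. Choose a nonzero term with $\xi(|y^{(\mathbf c)}|)$ maximal.

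The adjoint of left multiplication by $y^{(\mathbf c)}$ sends $X$ to a nonzero multiple of $X_{\mathbf c}$. This adjoint preserves $N^+$, because $N^+$ is the orthogonal complement of a left ideal. Thus $X_{\mathbf c}\in N^+\cap D=C$. Subtracting this term and repeating, we get $N^+=Y_{\ge1}\otimes C$, also over $\mathbb A$. Applying $T^{-k}$ gives the decomposition of $N$.

The character of $N^+$ is that of $U(\hat{\mathfrak n}\cap L\mathfrak p)$, so the character of $C$ is that of $U(\hat{\mathfrak n}\cap L\mathfrak l)$. Since $C_{\mathbb A}$ is saturated in $\mathbf U_{\mathbb A}^+$, its specialization embeds in $\bigcap_kT^kU(\hat{\mathfrak n})=U(\hat{\mathfrak n}\cap L\mathfrak l)$. The characters agree, so this embedding is onto. Finally, $T$ preserves the finite-dimensional spaces $\bigoplus_{\xi(\beta)=\ell}C_\beta$, so Lemma 1 gives $T^h=1$ on $C$.

(b) Let $I_a$ be the right ideal $\sum_{k<a}y_kN$. By (a), $N$ is the orthogonal sum of $I_a$ and $Y_{\ge a}C$, and the latter has finite-dimensional weight spaces.

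Let $X\in N^+$, so that $X\perp I_1$. Then $\langle X,ZZ'\rangle=0$ for $Z\in I_1$. For $Z\in N_\beta$ and $k\ll0$, the element $Zy_k$ has a weight with $\xi<0$, so it lies in $I_1$. Hence $\langle X,ZZ'\rangle=0$ also for $Z'\in I_a$ with $a\ll0$. Therefore $r_\beta X$ exists and lies in $N^+_\beta\otimes Y_{\ge a}C$. It vanishes unless $\beta$ is a sum of positive roots. The case of general $X$ follows by applying a power of $T$, since $0\le\nu(\beta)\le\nu(|X|)$ whenever $r_\beta X\ne0$.

(c) Coassociativity and commutation with $T$ follow from the definition. The last two assertions hold because $Y$ is the orthogonal complement of the left ideal $\sum_{\beta\ne0}NC_\beta$, and $y_a\perp I_a$.

For the remaining assertions it is enough to show that, for $X\in N^+$,

$$rX=\lim_{k\to\infty}(T\otimes T)^{-k}\,r^+(T^kX),\tag{6}$$

where each weight component is eventually constant. We have $T^kX\in N^+\cap T^k\mathbf U^+$. The statements about ideals in (U2) show that the $k$-th term of (6) lies in $(\mathbf U^+\cap T^{-k}\mathbf U^+)\otimes T^{-k}N^+$. For large $k$ its $\beta$-component therefore lies in $N^+_\beta\otimes T^{-k}N^+$. So does $r_\beta X$, and the two elements have the same pairings with this space. Hence they are equal. All first factors in (6) lie in $\mathbf U^+$, so multiplicativity passes to the limit. ∎

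For $y_a$ of height one, Proposition 2 gives elements $\psi_{ab}\in C_{\mathbb A}$ of weight $\beta_a-\beta_b$, with $\psi_{aa}=1$, such that

$$r(y_a)=y_a\otimes1+\sum_b\psi_{ab}\otimes y_b,\qquad r(\psi_{ab})=\sum_d\psi_{ad}\otimes\psi_{db},\qquad T\psi_{ab}=\psi_{a+n,b+n}.\tag{7}$$

All indices in (7) have height one. For $c\in C$ and $y\in Y$, let $c\cdot y$ be the orthogonal projection of $cy$ to $Y$. Then

$$cy=\sum v^{(|c_{(2)}|,|y|)}(c_{(1)}\cdot y)\,c_{(2)}.\tag{8}$$

To see this, compose $r$ with the projections of the first factor to $Y$ and of the second factor to $C$. The composite sends $yc$ to $y\otimes c$, so it is inverse to multiplication. Its value on $cy$ gives (8).

Define $R_{ab}^{a'b'}\in\mathbb A$ by $\psi_{aa'}\cdot y_b=\sum_{b'}R_{ab}^{a'b'}y_{b'}$. For weight reasons at most one $b'$ occurs. From (7) and (8) we obtain

$$\psi_{ad}\,y_b=\sum_{a',b'}v^{(\beta_{a'}-\beta_d,\beta_b)}R_{ab}^{a'b'}\,y_{b'}\psi_{a'd},\tag{9}$$

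$$\langle y_ay_b,\,y_{b'}y_{a'}\rangle=\langle y_{a'},y_{a'}\rangle\langle y_{b'},y_{b'}\rangle\Big(\delta_{ab'}\delta_{ba'}+v^{(\beta_{a'},\beta_b)}R_{ab}^{a'b'}\Big).\tag{10}$$

## §3. Growth of the structure constants of the algebra $N$

A *$y$-word* is a product of letters $y_k$ in any order. For a product $X$ of homogeneous letters, let $\|X\|$ be the sum of the numbers $|\xi(\beta)|$, where $\beta$ runs over the weights of the letters. In this section the height of all words is bounded by a fixed number, and constants may depend on this number.

For rational functions $\phi_i(v)$ and numbers $d_i\ge0$, we write $\phi_i\prec d_i$ if the following holds. The $\phi_i$ have a common denominator, and on each compact subset of $\mathbb C^*$ their numerators are bounded by $A^{1+d_i}$, for some $A$ independent of $i$. If all $\phi_i$ lie in $\mathbb A$, the maximum principle gives such a bound for the $\phi_i$ themselves.

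**Lemma 2.** *The algebra $Y$ is generated by the $y_a$ of height one. Moreover:*

*(a) $\langle X,X'\rangle\prec\|X\|+\|X'\|$ for $y$-words $X,X'$;*

*(b) $R_{ab}^{a'b'}\prec\xi(\beta_a-\beta_{a'})$ for the nonzero coefficients $R_{ab}^{a'b'}$.*

*Proof.* For dominant $\omega$, the algebra $Y_\omega^+=\bigcup_k\mathbf U^+[t_\omega^k]$ has finite-dimensional weight spaces. It specializes to $U(\mathfrak u'[z])$, where $\mathfrak u'$ is the nilradical of a standard parabolic subalgebra. So it is generated in height one, by Nakayama's lemma. Lemma 1 now gives the first assertion.

Statement (a) implies (b). Indeed, since $T^h=1$ on $C$, the coefficient $R_{ab}^{a'b'}$ does not change when $hn$ is added to both $a,a'$, or to both $b,b'$. So we may assume that $a'$ and $b$ are bounded, and apply (10).

Conversely, (b) implies (a) for words in letters of height one. By (7), the pairing $\langle y_{a_1}\cdots y_{a_m},X''y_d\rangle$ is $\langle y_d,y_d\rangle$ times the sum over $j$ of the pairings $\langle y_{a_1}\cdots\psi_{a_jd}\cdots y_{a_m},X''\rangle$, taken with bounded powers of $v$. Move $\psi_{a_jd}$ to the right by (9), and discard the terms orthogonal to $Y$. This leaves polynomially many pairings of shorter words. Their sizes are linear in $\|X\|+\|X'\|$ and their coefficients are exponentially bounded. We conclude by induction on $m$.

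Next we prove (b) for the standard Borel subalgebra and $w=t_\rho$, where $\rho$ is the sum of the fundamental coweights. Up to sign, the letters of height one are $z_{ik}=T^kE_i=\pm x^+_{ik}$. The weights of $C$ are nonnegative multiples of $\delta$. We have $\psi_{(i,k),(i,0)}\cdot z_{jl}=R_kz_{j,l+k}$, where $R_k$ does not depend on $l$. Pair (4) with $z_{j,l+k+1}z_{i0}$, for $k\ge1$ and $l\le-2$. By (10) the result is $R_{k+1}=\pm v^{(\alpha_i,\alpha_j)}R_k$. So (b) holds in this case, and hence (a) holds for words in the $x^+_{ik}$.

In general, use Lemma 1 to pass from $Y$ to $Y_\omega$. Lengths of dominant translations add, so $Y_\omega^+\subset Y_\rho^+$, and the latter is generated by the $x^+_{ik}$ with $k\ge0$. Every $T'y_k$ is therefore obtained from one of finitely many fixed polynomials in the $x^+_{ik}$ by a power of $T_{t_\omega}$, which only shifts the indices and changes signs. Apply a further power of $T_{t_\omega}$, of size linear in $1+\|X\|+\|X'\|$, to make all indices nonnegative. Then (a) follows from the Borel case. ∎

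This bound is too weak to be iterated, so we refine it. Let $X$ be a $y$-word and put $J=h\nu(|X|)$. List the slopes of its letters in nondecreasing order $t_1\le\dots\le t_J$, repeating the slope of each letter $y_k$ exactly $h\nu(\beta_k)$ times. Put

$$P_j(X)=t_1+\dots+t_j,\qquad\Omega(X)=-\sum_{j=1}^JP_j(X).$$

The numbers $P_j(X)$ describe a convex polygon, analogous to a Harder–Narasimhan polygon. We have $|\Omega(X)|\le\mathrm{const}\cdot\|X\|$. Shifting some indices by $\pm n$ changes $\Omega(X)$ by at most $J^2$.

**Proposition 3.** *Let $X$ be a $y$-word and $X'$ an ordered $y$-word with $\langle X,X'\rangle\ne0$. Then $d=\Omega(X)-\Omega(X')$ is nonnegative, and $\langle X,X'\rangle\prec d$.*

*Proof.* Write $X=y_{a_1}\cdots y_{a_m}$. Cut $X'$ as $X'_-X'_+$ and put $j=h\nu(|X'_-|)$. Then

$$\langle X,X'\rangle=\langle r(y_{a_1})\cdots r(y_{a_m}),\,X'_-\otimes X'_+\rangle.$$

In a nonzero term, let $\gamma_i$ be the weight of the first factor taken from $r(y_{a_i})$, and put $j_i=h\nu(\gamma_i)$. These are integers with $0\le j_i\le h\nu(\beta_{a_i})$ and $\sum j_i=j$. By Proposition 2(c), $\xi(\gamma_i)\ge s_{a_i}\nu(\gamma_i)$. Therefore

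$$P_j(X')=h\sum_i\xi(\gamma_i)\ \ge\ \sum_ij_is_{a_i}\ \ge\ P_j(X).$$

Between consecutive cuts $P_j(X')$ is linear in $j$, while $P_j(X)$ is convex. So $0\le P_j(X')-P_j(X)\le d$ for all $j$. In particular, the slopes of $X'$ satisfy $|t'_j-t_j|\le d$.

Suppose that $t_{j+1}-t_j>2d$. Then $t'_{j+1}>t'_j$, so $X'$ can be cut at $j$. Call a letter of $X$ *low* if its slope is at most $t_j$, and *high* otherwise. If $j_i>0$ for some high letter, then

$$\sum_i j_is_{a_i}\ge P_j(X)+t_{j+1}-t_j>P_j(X'),$$

which is impossible. So in every nonzero term, each low letter contributes $y_{a_i}\otimes1$ and each high letter contributes an element of $C\otimes Y$.

If moreover $t_{j+1}-t_j>2d+h$, apply $T^{-h}$ to the high letters of $X$ and to $X'_+$. The word $X'$ stays ordered, the differences $P_i(X')-P_i(X)$ do not change, and the preceding description of the nonzero terms still applies. Since $T^h=1$ on $C$, and weights change only by multiples of $\delta$, the pairing does not change either.

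We may thus assume that all gaps $t_{j+1}-t_j$ are at most $2d+h$. After applying a power of $T$ to both words, we have $\|X\|+\|X'\|\le\mathrm{const}\cdot(1+d)$. Now Lemma 2(a) applies. ∎

## §4. Realization of the algebra $Q_{\mathfrak p,\mu}(\mathcal E,\tau)$ by twisted traces

Let $\mathcal R$ be the ring of meromorphic functions of $(\tau,\lambda)\in\mathbb C\times\mathfrak a$ that have no pole along any hyperplane $\tau=\mathrm{const}$. A *trace of degree* $\gamma$ is an $\mathbb A$-linear map $f:N_{\mathbb A}\to\mathcal R$ that vanishes on the weights $\beta$ with $\bar\beta\neq\gamma$ and satisfies

$$f(Z\cdot TX)=\chi_\lambda(|X|)\,f(XZ).\tag{11}$$

Here both products are taken in $N$. We extend $f$ to $N$ by $\mathbb C(v)$-linearity. The *symbol* of $f$ is the polynomial

$$\sum_{c_1,\dots,c_n}f\big(y_1^{(c_1)}\cdots y_n^{(c_n)}\big)\,x_1^{c_1}\cdots x_n^{c_n}.$$

**Proposition 4.** *Every polynomial of degree $\gamma$ in $\mathcal R[x_1,\dots,x_n]$ is the symbol of exactly one trace of degree $\gamma$.*

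*Proof.* We must show that the monomials in $y_1,\dots,y_n$ form a basis of the quotient of $N_{\mathbb A}\otimes\mathcal R$ by the relations (11). We first show that they span. The relations give

$$f\big(Xy_b^{(c)}\big)=\chi_\lambda(c\beta_{b-n})f\big(y_{b-n}^{(c)}X\big),\qquad f\big(y_a^{(c)}X\big)=\chi_\lambda(c\beta_a)^{-1}f\big(Xy_{a+n}^{(c)}\big).\tag{12}$$

Let $[a,b]\supset[1,n]$. If $b>n$, the first relation reduces $Y_{[a,b]}$ to $Y_{[a,b-1]}$. If $a<1$, the second reduces it to $Y_{[a+1,b]}$. So $Y$ reduces to $Y_{[1,n]}$, with entire coefficients.

For $y\in Y$ and $c\in C_\beta$ with $\beta\ne0$, formula (8) gives

$$f(y\,Tc)=\chi_\lambda(\beta)\sum v^{(|c_{(2)}|,|y|)}f\big((c_{(1)}\cdot y)\,c_{(2)}\big).\tag{13}$$

The term with $c_{(1)}=1$ is $\chi_\lambda(\beta)v^{(\beta,|y|)}f(yc)$. In all other terms $\xi(|c_{(2)}|)<\xi(\beta)$. Apply (13) to $c,Tc,\dots,T^{h-1}c$ and use $T^hc=c$. This expresses $(1-\kappa)f(yc)$ through such lower terms, where

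$$\kappa=\big(\chi_\lambda(\beta)\,v^{(\bar\beta,\gamma-\bar\beta)}\big)^h.$$

If $\bar\beta=0$, then $\kappa$ is a constant of modulus less than $1$. Otherwise $\kappa$ is a nonconstant function of $\lambda$ for every $\tau$. So $1-\kappa$ is invertible in $\mathcal R$, and the monomials span.

To prove independence, pass to the discrete valuation ring $\mathcal D\supset\mathcal R$ of meromorphic functions with no pole along $\tau=0$. Its residue field is $M$. Our quotient is $H_0$ of the Hochschild complex of $N_{\mathbb A}\otimes\mathcal D$ with coefficients in itself, twisted by $\sigma$. This complex is torsion free. Modulo $\tau$ it computes the homology of $\mathfrak n$ with coefficients in $U(\mathfrak n)\otimes M$, where $Z\in\mathfrak n$ acts by $X\mapsto ZX-X\sigma(Z)$ [23, Ch. XIII].

The operator $1-\sigma$ is injective on $\mathfrak n\otimes M$, and $e_1,\dots,e_n$ span a complement to its image. On the associated graded algebra $S(\mathfrak n)\otimes M$, the element $Z$ acts as multiplication by $(1-\sigma)Z$. So the module is free over $U(\mathfrak n)\otimes M$, with the ordered monomials in $e_1,\dots,e_n$ as a basis.

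Thus modulo $\tau$ we have $H_1=0$, and our monomials form a basis of $H_0$. The vanishing of $H_1$ shows that $H_0$ over $\mathcal D$ has no $\tau$-torsion. A nontrivial linear relation among the monomials could therefore be divided by $\tau$ until it became nontrivial modulo $\tau$. This is impossible. ∎

From now on a *word* is a product of letters $\psi_{ab}$ and $y_a$, with all indices of height one. Let $N'$ be the $\mathbb C(v)$-span of the words. It is a $T$-stable subalgebra, and it contains $Y$ by Lemma 2.

**Lemma 3.** *Fix a trace $f$, a closed ball $K\subset\mathbb C\times\mathfrak a$, and a bound for the length of words. There are a nonzero entire function $D$ and a constant $A$ such that, for all such words $X$, the function $Df(X)$ is holomorphic on $K$ and $|Df(X)|\le A^{1+\|X\|}$ there.*

*Proof.* We may assume that the symbol of $f$ is a monomial. Then $f$ is entire on $Y_{\mathbb A}$.

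We first estimate $f$ on $Y$. By Proposition 3 there is $A_0>1$ with the following property on $K$. When a product $X$ of divided powers is expanded in ordered monomials $X'$, the coefficients are at most $A_0^{1+\Omega(X)-\Omega(X')}$. Let $m[a,b]$ be the maximum of $|f(X)|A_0^{-\Omega(X)}$ over $K$ and over the ordered monomials $X\in Y_{[a,b]}$.

If $X$ contains $y_b$ and $b>n$, the first relation (12) gives

$$|f(X)|A_0^{-\Omega(X)}\le\mathrm{const}\cdot(b-a+1)^{\mathrm{const}}\,|p|^{\xi(\beta_{b-n})}\,m[a,b-1].$$

The second relation gives the analogous bound at the other end, with $|p|^{-\xi(\beta_a)}$. Enlarge the interval alternately at its two ends. The factors in these bounds tend to zero, so $m[-k,k]$ is eventually constant. This proves the lemma for $y$-words, with $D=1$.

For a general word $X$, let $\ell(X)$ be the value of $\xi$ on the total weight of its letters $\psi$. These values lie in a fixed discrete subgroup of $\mathbb Q$. Move all letters $\psi$ to the right by (9). This increases neither $\|X\|$ nor the length. By Lemma 2(b) there is $A_1>1$ such that the terms in which $\ell$ drops by $s$ have coefficients of total modulus at most $A_1^{1+s}$. So it suffices to treat words in which all letters $\psi$ stand on the right.

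For such a word with $\ell(X)=\ell>0$, the $h$-fold application of (13) reads

$$(1-\kappa)f(X)=\sum\phi_{X'}f(X').$$

Here the $X'$ are words of the same kind, with $\|X'\|\le\|X\|$ and $\ell(X')<\ell$. After enlarging $A_1$, the coefficients with $\ell(X')=\ell-s$ have total modulus at most $|p|^\ell A_1^{1+s}$.

For large $\ell_0$ we have $|\kappa|\le\frac12$ on $K$ whenever $\ell>\ell_0$. Let $D$ be the product of the finitely many functions $1-\kappa$ that occur at the levels $0<\ell\le\ell_0$. Take the constant $A\ge1$ already found for $y$-words. Let $m(\ell)$ be the supremum of

$$|Df(X)|\,A^{-\|X\|}(2A_1)^{-\ell}$$

over $K$ and over these words with $\ell(X)=\ell$. By induction, every $m(\ell)$ is finite. For $\ell>\ell_0$ we have

$$m(\ell)\le2A_1|p|^\ell\sum_{s>0}2^{-s}m(\ell-s).$$

Hence $m(\ell)$ is bounded. Since $\ell(X)\le\|X\|$, the lemma follows. ∎

We can now define the product. For $b\in\Lambda$, let $b^\perp$ be its projection to the orthogonal complement of $\mathfrak a$ in $\mathfrak h$. On this complement $w-1$ is invertible. Put

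$$B(a,b)=\big(a,(w-1)^{-1}b^\perp\big)+\frac{\nu(a)\xi(b)-\xi(a)\nu(b)}{(\nu,\nu)}.$$

By (5),

$$B(wa,wb)=B(a,b),\qquad B(a,wb)-B(a,b)=(a,b)-(a^\circ,b).\tag{14}$$

For traces $f,g$ of degrees $\gamma,\gamma'$ and for $X\in N'$, define

$$(f*g)_\lambda(X)=\sum v^{B(|X_{(1)}|,|X_{(2)}|)}\,f_{\lambda-\tau\gamma'^\circ}(X_{(1)})\;g_{\lambda+\tau\gamma^\circ}(X_{(2)}).\tag{15}$$

The subscripts give the value of the variable $\lambda$, and the terms are grouped by the weight of $X_{(1)}$.

**Proposition 5.** *The series (15) converges to a meromorphic function. The resulting functional is the restriction to $N'$ of a unique trace of degree $\gamma+\gamma'$. The product $*$ is associative.*

*Proof.* Fix a word $X$ and a ball $K$. By (7), $rX$ is a sum of tensor products $X_{(1)}\otimes X_{(2)}$ of words of bounded length, with bounded powers of $v$. Put $\ell=\xi(|X_{(1)}|)$. This number is bounded below, and the number of terms with a given $\ell$ grows polynomially. Both $\|X_{(1)}\|$ and $\|X_{(2)}\|$ are at most $\ell+\mathrm{const}$.

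After multiplication by one entire function, Lemma 3 bounds all three factors in (15) exponentially in $\ell$. To obtain decay, use (11) with $Z=1$. For every $k$,

$$f(X_{(1)})=f(T^{-k}X_{(1)})\prod_{j=1}^k\chi_\lambda(w^{-j}|X_{(1)}|).$$

The product is at most $\mathrm{const}_k\,|p|^{k\ell}$, and $\|T^{-k}X_{(1)}\|\le\ell+\mathrm{const}_k$. So the terms are bounded by $\mathrm{const}_k\,(A|p|^k)^\ell$, with $A$ independent of $k$. Taking $k$ large proves absolute and uniform convergence on $K$.

The same estimate, applied to the first two factors, proves absolute convergence of the series obtained from $(r\otimes1)rX=(1\otimes r)rX$. Both ways of bracketing a triple product give this series, with the same powers of $v$ and the same shifts of $\lambda$.

If $X\in Y_{\mathbb A}$, each weight component of (15) lies in $\mathcal R$, because $r$ preserves $N_{\mathbb A}$. Suppose that our entire multiplier vanishes to order $j$ along $\tau=\tau_0$. Then its product with each component vanishes there to order at least $j$. By the maximum principle we can cancel $(\tau-\tau_0)^j$ and keep locally uniform convergence. Thus $(f*g)(X)\in\mathcal R$, and the series itself converges uniformly near a general point of each hyperplane $\tau=\tau_0$.

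It remains to check (11) on $N'$. Let $a,b$ be the weights of $X_{(1)},X_{(2)}$, and let $c,d$ be those of $Z_{(1)},Z_{(2)}$. Use the multiplicativity of $r$, and use (11) for $f$ and $g$. On the two sides of (11) for $f*g$, the expression

$$\chi_\lambda(|X|)\,f(X_{(1)}Z_{(1)})\,g(X_{(2)}Z_{(2)})$$

occurs multiplied by powers of $v$. The two exponents are

$$(d,wa)+B(c+wa,d+wb)-(b^\circ+d^\circ,a)+(a^\circ+c^\circ,b)$$

and

$$(b,c)+B(a+c,b+d).$$

They are equal by (14) and its consequence $B(wa,d)-B(a,d)=(a^\circ,d)-(wa,d)$.

The reductions (12) and (13) stay inside $N'$. So a functional of degree $\gamma+\gamma'$ on $N'$ that satisfies (11) is determined by its symbol. By Proposition 4, $f*g$ therefore extends to a unique trace. Associativity now follows from the convergence of the triple series. ∎

Identifying traces with their symbols, we obtain an associative product of the form (3) on $\mathcal R[x_1,\dots,x_n]$. Its unit is the counit of $N$. Restriction to a fixed $\tau$ is a surjective homomorphism $\mathcal R\to M$ compatible with the shifts. This defines $Q_{\mathfrak p,\mu}(\mathcal E,\tau)$ for every $\tau\in\mathbb C$.

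If $\mathfrak a=\mathfrak z$, then $\bar\beta=0$ for all weights $\beta$ of $C$, so every $\kappa$ is constant. In this case the traces with monomial symbols are entire, and so are the structure constants. This proves part (a) of the Theorem.

## §5. The Poisson algebra $q_{\mathfrak p,\mu}(\mathcal E)$

By (6), at $\tau=0$ the map $r$ is the usual coproduct $\Delta$ of $U(\mathfrak n)$. The element $u=u(x)$ is group-like in the completion of $U(\mathfrak n)$ by height, and the symbol of $f$ is $f(u)$. So at $\tau=0$, formula (15) gives the usual product of polynomials. Consequently

$$\{f,g\}=\frac1{2\pi i}\,\frac{d}{d\tau}(f*g-g*f)\Big|_{\tau=0}$$

is a Poisson bracket on $M[x_1,\dots,x_n]$. We denote this Poisson algebra by $q_{\mathfrak p,\mu}(\mathcal E)$.

Let $F$ be a ratio of two homogeneous elements of equal degree. By Proposition 1, its differential at a general point belongs to $H^1(\mathfrak p_{\mathcal P})^*$. So (1) defines a bracket of such functions. We normalize Serre duality by pairing two loops through the constant term of the invariant form.

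**Proposition 6.** *On ratios of homogeneous elements of equal degree, the bracket of $q_{\mathfrak p,\mu}(\mathcal E)$ is $-2$ times the bracket (1).*

*Proof.* Write $Z\wedge Z'=Z\otimes Z'-Z'\otimes Z$. Let $L\mathfrak g=\mathfrak n\oplus\mathfrak h\oplus\mathfrak n^-$ be the decomposition by weights. Put $\mathbf r=\sum Z_j^-\wedge Z_j^+$, where $Z_j^+$ and $Z_j^-$ are dual homogeneous bases of $\mathfrak n$ and $\mathfrak n^-$. Let $r'$ be the value of $(r-r^{\mathrm{op}})/(v-1)$ at $v=1$. Regard weights as elements of $\mathfrak h$. Then, for $X\in U(\mathfrak n)$,

$$r'X+\sum\big(X_{(1)}\,|X_{(2)}|\otimes X_{(2)}-X_{(1)}\otimes X_{(2)}\,|X_{(1)}|\big)=[\Delta X,\mathbf r].\tag{16}$$

Indeed, with $\hat{\mathfrak n}$ and $r^+$ in place of $\mathfrak n$ and $r$, this is the standard classical limit of the Drinfeld–Jimbo coproduct $\sum X_{(1)}K_{|X_{(2)}|}\otimes X_{(2)}$. Conjugate that identity by $T^{-k}$. The subalgebras $T^{-k}\hat{\mathfrak n}$ tend to $\mathfrak n$ weight by weight, so (6) gives (16).

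Let $H_i$ be an orthonormal basis of $\mathfrak h$. Put $\epsilon_i=\operatorname{Ad}u^{-1}H_i-H_i$ and $\Pi=\mathbf r-\operatorname{Ad}u^{-1}\mathbf r$. For $X=u$, formula (16) becomes

$$r'u=(u\otimes u)\Big(\Pi-\sum_iH_i\wedge\epsilon_i\Big).$$

The tensor in parentheses has both factors in $L\mathfrak g\cap U(\mathfrak n)=\mathfrak n$.

Let $\mathbf e=\sum_k\beta_kx_k\,\partial/\partial x_k$, a derivation with values in $\Lambda\otimes\mathbb C$. We may differentiate (15) term by term. The derivatives in $\tau$ of the functionals $f$ and $g$ cancel in the commutator, because $\Delta$ is cocommutative. We obtain

$$\{f,g\}=(f\otimes g)(r'u)+B(\mathbf ef,\mathbf eg)-B(\mathbf eg,\mathbf ef)+\frac1{\pi i}\big(f\,\partial_{\gamma^\circ}g-g\,\partial_{\gamma'^\circ}f\big),\tag{17}$$

where the last two derivatives are taken in $\lambda$.

Now pass to ratios $F,F'$ by the Leibniz rule. The last term of (17) disappears. The vectors $\mathbf eF$ and $\mathbf eF'$ are orthogonal to $\mathfrak a$, so the second summand of $B$ disappears as well.

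Identify a holomorphic loop $Z$ in $\mathfrak p$ with the variation $uZa_\lambda$ of the multiplier. Then $dF$ is a functional $\Phi$ on such loops that vanishes on the image of $\partial$. Define $\Phi'$ from $F'$ in the same way.

By (11), the functional $Z\mapsto f(uZ)$ on $\mathfrak n$ also vanishes on $\partial\mathfrak n$. On $e_1,\dots,e_n$ it is the differential of the symbol of $f$. By induction on the height, $\partial\mathfrak n$ and $e_1,\dots,e_n$ span $\mathfrak n$. So for ratios the first term of (17) equals $(\Phi\otimes\Phi')(\Pi-\sum H_i\wedge\epsilon_i)$.

For $H\in\mathfrak h$ we have $\Phi(\operatorname{Ad}u^{-1}H-H)=(\mathbf eF,H)$. The equation $\Phi(\partial H)=0$ then gives $\Phi((w-1)H)=(\mathbf eF,H)$. Hence

$$\sum_i\Phi(H_i)\Phi'(\epsilon_i)=\Phi(\mathbf eF')=B(\mathbf eF,\mathbf eF').$$

The terms containing $B$ therefore cancel those containing $H_i$, and

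$$\{F,F'\}=(\Phi\otimes\Phi')(\Pi).$$

By Serre duality, represent $\Phi$ and $\Phi'$ by holomorphic loops in $\mathfrak g$. Put $Z=\operatorname{Ad}u\,\Phi$ and $Z'=\operatorname{Ad}u\,\Phi'$. The loop $Z$ lifts the section of $(\mathfrak g/\mathfrak u)_{\mathcal P}$ that corresponds to $dF$. Thus $\partial Z=\sigma Z-\Phi$ takes values in $\mathfrak u$, and the bracket (1) equals $(\partial Z,\Phi')$.

As a skew form on holomorphic loops, $\mathbf r(Z,Z')=(Z_+-Z_-,Z')$, where $Z_\pm$ are the components in $\mathfrak n$ and $\mathfrak n^-$. All sums here converge absolutely, and this form is $\sigma$-invariant. Loops in $\mathfrak u$ are orthogonal to each other. Therefore

$$\{F,F'\}=\mathbf r(\Phi,\Phi')-\mathbf r(\Phi+\partial Z,\Phi'+\partial Z')=-(\partial Z,\Phi')+(\Phi,\partial Z').$$

Finally, $(\sigma Z,\sigma Z')=(\Phi,\Phi')$ gives $(\partial Z,\Phi')+(\Phi,\partial Z')=0$. So $\{F,F'\}=-2(\partial Z,\Phi')$. ∎

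This proves part (b) of the Theorem.

## §6. The algebra $Q_{\mathfrak p,\mu}(\mathcal E,\tau)$ for general $\tau$. Examples

Let $\mathcal F$ be the countable field generated over $\mathbb Q$ by the functions $c_{\mathbf{ab}}^{\mathbf c}(\tau,\lambda+\tau\beta^\circ)$, $\beta\in\Lambda$. Only countably many hyperplanes $\tau=\tau_0$ occur in the divisors of its nonzero elements. For any other $\tau_0$, restriction to $\tau=\tau_0$ embeds $\mathcal F$ in $M$.

The order of vanishing along $\tau=0$ is a valuation of $\mathcal F$. Extend it to $M$ through this embedding. Let $\mathcal O$ be the valuation ring and $\mathbb k$ its residue field. The structure constants of $Q=Q_{\mathfrak p,\mu}(\mathcal E,\tau_0)$ and their shifts lie in $\mathcal O$, and they reduce to those of $\mathbb k[x_1,\dots,x_n]$.

**Proposition 7.** *Parts (c) and (d) of the Theorem hold.*

*Proof.* Take two nonzero homogeneous elements. Rescale their shifted coefficient vectors in (3) so that these vectors have entries in $\mathcal O$ and nonzero reductions. The product then reduces to a product of two nonzero polynomials. So $Q$ is a domain.

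Regard $Q$ as a left vector space over its degree zero part $M$. Right multiplication by $x^{\mathbf b}$ is linear and preserves the $\mathcal O$-span of the monomials. It reduces to ordinary multiplication by $x^{\mathbf b}$. So the ordered $*$-monomials form a basis.

A graded right ideal is a left $M$-subspace. It reduces to a graded ideal of $\mathbb k[x_1,\dots,x_n]$ with the same Hilbert function. Hence graded right ideals satisfy the ascending chain condition. Order the degrees first by height and then lexicographically. Passing to leading terms gives the chain condition for all right ideals. Left ideals are treated in the same way. This proves (c).

If $\dim\mathfrak a=1$, there are no shifts and the structure constants are entire. Put $\lambda=0$, grade by height, and repeat the argument with $\mathbb C$ in place of $M$. The $\mathcal O$-span of the monomials is now a graded $\mathcal O$-algebra whose components are finite free modules.

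By Nakayama's lemma in each degree, the Koszul resolution of $\mathbb k$ lifts step by step to a free resolution of the trivial module $\mathcal O$. Modulo the maximal ideal, the dual complex has only one cohomology group. It is in position $n$ and has dimension one. Hence the dual complex over $\mathcal O$ has cohomology only in position $n$, and this cohomology is free of rank one.

After extending scalars to $\mathbb C$, we obtain global dimension $n$ and the Gorenstein condition. The growth is polynomial by (2). If $\mathfrak u$ is abelian, all $x_k$ have height one and the resolution is linear, so the algebra is Koszul. ∎

**Example 1.** Let $\mathfrak p$ be maximal and suppose that the simple factors of $\mathfrak l$ are $sl_{k_j}$. Let $\mu$ project to a generator of each $\mathbb Z/k_j$. Then $w$ rotates the affine Dynkin diagram of each factor transitively, so $\dim\mathfrak a=1$. Every simple $\mathfrak g$ has such a $\mathfrak p$, with infinitely many such positive $\mu$.

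For instance, let $\mathfrak g=sp_{2k}$ or $so_{2k}$, with $\mathfrak l=gl_k$. Let $V$ be a stable bundle of rank $k$ and degree $d>0$. We obtain elliptic deformations of the polynomial rings on $H^0(S^2V)$ and $H^0(\Lambda^2V)$, with $d(k+1)$ and $d(k-1)$ generators. For general $\tau$ they are Koszul and regular.

**Example 2.** Let $\mathfrak g=sl_2$ and $w=t_{n\rho}$. Put $y(z)=\sum y_{k+1}z^k$ and $\psi(z)=\sum\psi_{k+1,1}z^k$. Formulas (4), (7), (9) and (10) give

$$r\,y(z)=y(z)\otimes1+\psi(z)\otimes y(z),\qquad\psi(z)y(z')=R(z/z')\,y(z')\psi(z),\qquad R(t)=\frac{1-v^{-2}t}{1-v^2t}.$$

Let $|v|<1$, and choose $\lambda$ with $\chi_\lambda(\beta_1)=1$. Put

$$(t)_\infty=\prod_{j\ge0}(1-p^jt),\qquad\theta(t)=(t)_\infty(p/t)_\infty,\qquad\phi(t)=\frac{\theta(t)}{(v^2t)_\infty(v^2p/t)_\infty}.$$

Then $\phi(t)=v^2R(t)\phi(1/t)$ and $\phi(pt)=\phi(1/t)$, and $\phi$ has no poles for $|p|\le|t|\le1$. Let $\tilde f$ be a symmetric holomorphic function on $(\mathbb C^*)^m$ with $\tilde f(pz_1,z_2,\dots,z_m)=z_1^{-n}\tilde f(z_1,\dots,z_m)$. Define $f$ by the Laurent expansion, on the unit torus, of

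$$f\big(y(z_1)\cdots y(z_m)\big)=\tilde f(z_1,\dots,z_m)\prod_{a<b}\phi(z_a/z_b).$$

This respects (4), and those relations define $Y$ because they suffice to order every word. It also satisfies (11). By comparing dimensions, we obtain all traces of height $m$ in this way.

Formula (13) shows that each letter $\psi(z_b)$ placed on the right contributes the factor $\prod_a\prod_{j\ge1}R(p^jz_b/z_a)$. For $f,g$ of heights $m,m'$, formula (15) therefore becomes

$$\widetilde{f*g}=\sum_{I,J}\tilde f(v^{-2m'/n}z_I)\,\tilde g(v^{2m/n}z_J)\prod_{a\in I,\ b\in J}\frac{\theta(v^2z_a/z_b)}{\theta(z_a/z_b)},$$

where $I\sqcup J=\{1,\dots,m+m'\}$ and $I$ has $m$ elements. After the substitution $z\mapsto v^{2m/n}z$ in height $m$, this is the functional realization of $Q_n(\mathcal E,-2\tau/n)$ given by formula (1) of [4].
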